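# A linear zone theorem for convex curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zone of any convex curve in an arrangement of $n$ lines has complexity $O(n)$, with an absolute constant. The best previous bound was $O(n\alpha(n))$, due to Edelsbrunner, Guibas, Pach, Pollack, Seidel and Sharir, and linearity was open even for a circle. The proof resembles the reduction to binary formations of Geneson, Prasad and Tidor. We show that every sufficiently long $ababa$-free sequence contains a zigzag along which several prescribed rankings are simultaneously monotone. For three geometrically defined rankings, an area inequality excludes such a zigzag.

## 1. Introduction

The *cells* of a set $L$ of $n$ lines in the plane are the components of the complement of their union. The *zone* of a set $\Gamma$ consists of the cells whose closures meet $\Gamma$. Its *complexity* is the sum of the numbers of edges of these cells. A *convex curve* is any subset of the boundary of a planar convex set.

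### Previous results

The classical zone theorem says that the zone of a line has complexity $O(n)$ [4, 6]. For a convex curve, Edelsbrunner et al. [5] proved the bound $O(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function. They encoded the zone by a sequence with no subsequence of the form $ababa$, to which the Hart–Sharir bound [8] applies. Bern, Eppstein, Plassmann and Yao [2] refined the bound for convex polygons with few sides.

The part of the zone outside the curve is known to have linear complexity. Whether the inner part does is a longstanding open problem [2, 9, 11, 12]. Sharir and Agarwal [12, p. 112] also asked whether superlinear lower envelopes can be formed by segments with endpoints on a convex curve. Arbitrary segments can form envelopes of size $\Omega(n\alpha(n))$, by Wiernik and Sharir [13].

Nivasch [9] conjectured that the zone of a circle is linear. He proved that a certain Hart–Sharir sequence cannot occur in it, which rules out the known superlinear constructions but does not improve the upper bound. He also observed that the answer for pseudolines is $\Theta(n\alpha(n))$, so any improvement must use straightness.

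### New results

**Theorem 1.** *There is an absolute constant $c$ such that the zone of every convex curve in every arrangement of $n$ lines has complexity at most $cn$.*

No smoothness or general position is assumed. The order of magnitude is optimal, since a single cell can have $n$ edges. Theorem 1 proves Nivasch's conjecture, and part (a) of the following corollary answers the question of Sharir and Agarwal.

**Corollary 2.**

*(a) For $n$ segments with endpoints on a convex curve, the unbounded face of their arrangement has $O(n)$ vertices, and their lower envelope has complexity $O(n)$.*

*(b) The zone of a real algebraic plane curve of degree $D$ in an arrangement of $n$ lines has complexity $O_D(n)$.*

### Method

A *formation* is a concatenation of permutations of one set. It is *binary* if every permutation equals the first one or its reverse. Geneson, Prasad and Tidor [7] bound extremal functions in two stages. They show that a long sequence contains a binary formation, and then check that every binary formation contains the forbidden object.

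Our proof has two similar stages, but the objects being permuted are arcs of the curve. They are ranked according to horizontal length, change of slope, and depth below the chord. The Erdős–Szekeres argument of [7] does not suffice here, because the chosen arcs must be the consecutive arcs between the endpoints of a particular configuration of chords. Theorem 3 is the required replacement. Sections 2 and 3 are purely combinatorial, Section 4 checks the binary cases, and Section 5 proves Theorem 1.

The decomposition in Step 0 below is standard for Davenport–Schinzel sequences [1, 10]. The geometric meaning of zigzags, and the use of rapidly growing gaps to obstruct them, appear for the parabola in [9]. Related six-point configurations are studied in [3]. The proof of Theorem 1 is self-contained.

## 2. Binary formations in long $ababa$-free sequences

A *block sequence* is a sequence $S=B_1\cdots B_N$ with the following properties:

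- Each block $B_p$ is a possibly empty list of distinct letters.
- Each letter occurs at least twice, and its first and last occurrences are alone in their blocks.
- There is no subsequence $ababa$ with $a\ne b$.

We call $1,\dots,N$ the *positions*. The positions $l(a)<r(a)$ of the first and last occurrences of $a$ are its *left* and *right ends*. All ends are distinct, so there are at most $N/2$ letters. We use $ababa$-freeness in the following form.

> **(A)** If $l(a)<l(b)<p<q$, the letter $a$ occurs at $p$, and $b$ occurs at $q$, then $r(a)<q$.

A *$k$-chain* is a set of letters $a_1,\dots,a_k$ such that
$$l(a_1)<\dots<l(a_k)<r(a_1)<\dots<r(a_k)$$
and every $a_i$ occurs strictly between $l(a_k)$ and $r(a_1)$. These are the zigzags of the abstract. A subset of a chain is a chain. If $q_1<\dots<q_{2k}$ are the ends of a chain, its *arcs* are the $2k-1$ intervals $[q_i,q_{i+1}]$.

The *gaps* are the half-integers $\frac32,\frac52,\dots,N-\frac12$. A *ranking* is an injective real function $\pi$ on the gaps. For positions $p<q$, the *rank* $\pi[p,q]$ is the maximum of $\pi$ over the gaps in $[p,q]$.

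**Theorem 3.** *For all $d\ge1$ and $k\ge2$ there is a constant $C$ with the following property. Let $S$ be a block sequence with $N$ blocks and length $|S|>CN$, and let $\pi_1,\dots,\pi_d$ be rankings. Then $S$ has a $k$-chain, with ends $q_1<\dots<q_{2k}$, such that for each $i$ the sequence*
$$\pi_i[q_1,q_2],\ \pi_i[q_2,q_3],\ \dots,\ \pi_i[q_{2k-1},q_{2k}]$$
*is strictly monotone.*

In particular, the $d$ orderings of the arcs by rank make up a binary formation.

**Proof.** Append empty blocks and extend the rankings so that $N$ is a power of two. This at most doubles $N$.

A *dyadic interval* is a set of positions $\{(i-1)2^h+1,\dots,i2^h\}$. Any two are disjoint or nested. A dyadic interval $Y$ with $|Y|\ge2$ has a left half $Y^-$ and a right half $Y^+$. Sums over $Y$ run over these intervals. Let $Z(a)$ be the smallest dyadic interval containing both ends of $a$.

We attach a chain to each $Y$, prune these chains in Steps 1–3, and find the required subchain in Steps 4 and 5.

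### Step 0. Decomposing into chains

Let $K(Y)$ be the set of letters $a$ such that $l(a)\in Y^-$, $a$ occurs in $Y^+$, and $r(a)>\max Y$. Define $K'(Y)$ by the mirror-image conditions.

The set $K(Y)$ is a chain. Indeed, if $a,b\in K(Y)$ and $l(a)<l(b)$, then (A), with $p\in Y^+$ and $q=r(b)$, gives $r(a)<r(b)$.

A letter with $m$ occurrences occurs in both halves of exactly $m-1$ dyadic intervals. Consider a pair $(a,Y)$ such that $a$ occurs in both halves of $Y$.

- If both ends of $a$ lie in $Y$, then $Y=Z(a)$.
- If exactly one end lies in $Y$, then $a\in K(Y)\cup K'(Y)$.
- For each $Y$, at most one such $a$ has neither end in $Y$, by (A) with $p\in Y^-$ and $q\in Y^+$.

Therefore
$$|S|\le 2N+\sum_Y|K(Y)|+\sum_Y|K'(Y)|.$$
The theorem is invariant under reversal, so we may assume
$$\sum_Y|K(Y)|\ge |S|/2-N. \tag{1}$$

We will use the following consequence of (A).

> **(B)** Let $Y\subsetneq Y'$, $a\in K(Y)$ and $b\in K(Y')$. If $l(a)<l(b)$ and $l(b)\in Y^-$, then $r(a)\in Y'$, and hence $Z(a)\subseteq Y'$.

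To see this, note that $Y$ contains $l(b)$ and so lies in the left half of $Y'$. Apply (A) to an occurrence of $a$ in $Y^+$ and an occurrence of $b$ in the right half of $Y'$.

Since members of $K(Y')$ end outside $Y'$, (B) implies
$$|K(Y)\cap K(Y')|\le1\qquad\text{for }Y\subsetneq Y'. \tag{2}$$

We now delete letters from the sets $K(Y)$, keeping the same notation. Deletion preserves (B). When $Y$ is fixed, we list the current members of $K(Y)$ as $a_1,\dots,a_t$ in order of their left ends, and write
$$l_j=l(a_j),\qquad r_j=r(a_j),\qquad Z_j=Z(a_j),\qquad e_j=\max Z_j.$$

### Step 1. Separating the scales of the right ends

For a letter $a$, let $Y_1\subsetneq\dots\subsetneq Y_m$ be the intervals with $a\in K(Y_i)$. Simultaneously for all $a$ and $i$, delete $a$ from $K(Y_i)$ if $i\ge m-1$ or $|Y_{i+2}|<|Y_{i+1}|^4$.

The first condition causes at most $N$ deletions. A deletion under the second condition is determined by the pair $(Y_{i+1},Y_{i+2})$, by (2). An interval of size $2^h$ lies in fewer than $3h$ larger dyadic intervals of size less than $2^{4h}$. So there are at most $\sum_{h\ge1}3hN/2^h=6N$ such deletions.

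Suppose $a$ survives in $K(Y_i)$, and $b\in K(Y_i)$ has $l(b)<l(a)$. Applying (B) to the sets before deletion gives $Z(b)\subseteq Y_{i+1}$. Also $Z(a)\supseteq Y_{i+2}$. Hence every chain $K(Y)$ now satisfies
$$Y\subsetneq Z_1\subsetneq Z_2\subsetneq\cdots,\qquad |Z_{j+1}|\ge|Z_j|^4,\qquad r_j\le e_j<r_{j+1}. \tag{3}$$
The last inequality holds because otherwise $Z_j$ would contain both ends of $a_{j+1}$.

### Step 2. Removing exceptional intervals

Let $\pi$ be one of the rankings, and let $I$ be a dyadic interval not containing position $1$. Let $g_\pi(I)$ be the highest-ranked gap of the form $p-\frac12$ with $p\in I$. Let $g'_\pi(I)$ be the nearest gap to its left that has higher rank, if there is one.

Call $Y$ *exceptional* if, for some $\pi$ and $I$, all positions of $Y$ are within distance $\sqrt{|I|}$ of $g'_\pi(I)$. Empty $K(Y)$ for every exceptional $Y$.

The dyadic intervals of size at least two inside a window of $w$ positions have total size at most $w\log_2w$. The window for $I$ has at most $3\sqrt{|I|}$ positions, and $|K(Y)|\le|Y|$. So the number of deletions is at most
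$$d\sum_{h\ge0}\frac N{2^h}\cdot3\cdot2^{h/2}\Big(\frac h2+2\Big)=O(dN).$$

### Step 3. Making the peaks monotone

Treat the rankings one at a time. For the current ranking $\pi$, the *peak* of $a$ is the highest-ranked gap in $[l(a),r(a)]$. Simultaneously for all $a$ and $Y$, delete $a$ from $K(Y)$ if there are $b,c\in K(Y)$ that have the same peak as $a$ and satisfy $l(b)<l(a)<l(c)$.

We claim that each letter is deleted at most three times. Suppose $a$, with peak $g$, is deleted from both $K(Y)$ and $K(Y')$, where $Y\subsetneq Y'$. For the letter $b\in K(Y)$ causing the first deletion, (B) gives $g<r(b)\le\max Y'$. For the letter $c\in K(Y')$ causing the second, we have $l(c)\notin Y^-$, since otherwise (B) would give $r(a)\in Y'$. Thus $g>l(c)>\max Y^-$, and so
$$\max Y^-<g<\max Y'.$$
Four deletions, at $Y_1\subsetneq Y_2\subsetneq Y_3\subsetneq Y_4$, would give $g<\max Y_2\le\max Y_3^-<g$. This proves the claim.

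Now at most two members of each $K(Y)$ share any peak. Keep at least half of its members so that their peaks are distinct. For $i<j<m$ we have
$$[l_j,r_j]\subseteq[l_i,r_i]\cup[l_m,r_m].$$
So the sequence of ranks $\pi[l_j,r_j]$ has no interior local maximum. It consists of a decreasing part followed by an increasing part. Keep the longer part.

After all rankings have been treated, each chain has one of $2^d$ patterns of directions. Keep the chains with the pattern of largest total size, and empty the others. The rankings are now divided into two sets $\mathcal U$ and $\mathcal D$, the same for every $Y$, for which the peak ranks increase and decrease, respectively. It follows that every chain satisfies
$$\pi[r_{j-1},r_j]>\pi[l_1,r_{j-1}]\qquad(\pi\in\mathcal U,\ 1<j\le t), \tag{4}$$
$$\pi[l_j,l_{j+1}]>\pi[l_{j+1},r_t]\qquad(\pi\in\mathcal D,\ 1\le j<t). \tag{5}$$

The sets $K(Y)$ are now final, and (3) still holds. Define
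$$K^*(Y)=\{a_j\in K(Y):\ j\text{ is even and }3k+\sqrt{|Y|}<j<t\}.$$
By (1) and Steps 1–3, $\sum_Y|K(Y)|\ge 8^{-d}|S|/2-O(dN)$. Also $\sum_Y(k+\sqrt{|Y|})=O(kN)$. So if $C$ is large enough, then
$$\sum_Y|K^*(Y)|>2N. \tag{6}$$

### Step 4. The decreasing rankings

Fix $Y$ with $K(Y)$ nonempty, and let $\pi\in\mathcal D$. We claim that
$$\pi[e_1,e_2]>\pi[e_2,e_3]>\dots>\pi[e_{t-2},e_{t-1}]. \tag{7}$$

Suppose instead that $\pi[e_{j-1},e_j]<\pi[e_j,e_{j+1}]$ for some $2\le j\le t-2$. Let $g$ be the highest-ranked gap in $[e_j,e_{j+1}]$. The positions $e_j+1,\dots,e_{j+1}$ form a disjoint union of dyadic intervals, each of size at least $|Z_j|$. So $g=g_\pi(I)$ for one of these intervals $I$.

No gap between $e_{j-1}$ and $g$ outranks $g$. Some gap in $[l_1,l_2]$ does, by (5) and the inequality $e_{j+1}<r_t$. Hence $g'_\pi(I)$ exists and lies between $l_1$ and $e_{j-1}$. Both of these positions, and all of $Y$, lie in $Z_{j-1}$. Since $|Z_{j-1}|\le|Z_j|^{1/4}\le\sqrt{|I|}$, the interval $Y$ is exceptional. This contradiction proves (7).

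Now take any $k$ letters of $K^*(Y)$, and consider the arcs of the chain they form.

For $\pi\in\mathcal D$, every arc outranks all later arcs. For an arc between two left ends, this follows from (5). An arc ending at $r_j$ contains $[e_{j-2},e_{j-1}]$, because all chosen indices are even and at least $4$. The later arcs lie in $[e_{j-1},e_{t-1}]$, so (7) applies.

For $\pi\in\mathcal U$, an arc ending at $r_j$ contains $[r_{j-1},r_j]$, and all earlier arcs lie in $[l_1,r_{j-1}]$. By (4), it outranks all earlier arcs.

It therefore remains to find $k$ letters in a single set $K^*(Y)$ such that the arcs between their *left* ends increase in rank for every $\pi\in\mathcal U$.

### Step 5. The increasing rankings

We will interleave the left ends of one chain with the right ends of another.

For $a\in K^*(Y)$, let $s(a,Y)$ be the largest power of two $s$ such that $s^4\le|Y|$ and the interval $[l(a),l(a)+s^2)$ contains at most $s$ left ends of $K^*(Y)$. The value $s=1$ always qualifies. Left ends are distinct integers, so maximality gives the following.

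> **(C)** If $R>s(a,Y)$ is a power of two and $R^4\le|Y|$, then $K^*(Y)$ has a left end in $[l(a)+R,\ l(a)+R^2)$.

The *box* of $(a,Y)$ is the dyadic interval of size $s(a,Y)^2$ containing $l(a)$. It is contained in $Y^-$. For a fixed $Y$, at most $s$ pairs $(a,Y)$ share a given box of size $s^2$, as one sees by applying the definition to the leftmost of them.

If every box were used by only one $Y$, the number of pairs would be at most
$$\sum_{s=1,2,4,\dots}\frac N{s^2}\cdot s\le2N,$$
contrary to (6). So there are pairs $(a,Y)$ and $(a',Y')$ with $Y\subsetneq Y'$ and the same box, say of size $s^2$.

Put $z=l(a')$. In the rest of the proof, $l_j,r_j,Z_j,e_j$ refer to $K(Y)$, the chain of the smaller interval. We have $z\in Y^-$ and $|z-l(a)|<s^2\le\sqrt{|Y|}$. The index of $a$ in $K(Y)$ exceeds $3k+\sqrt{|Y|}$, so $l_{3k}<z$. By (B),
$$Z_j\subseteq Y'\qquad(1\le j\le3k).$$

Let $R_j=|Z_j|$. For $j\le3k-2$ we have $R_j>s$ and $R_j^4\le R_{j+1}\le|Y'|$. By (C) applied to $(a',Y')$, the set $K^*(Y')$ has a left end $z_j$ with
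$$z+R_j\le z_j<z+R_j^2.$$
Since $z\in Z_j$, we get $z_j>e_j\ge r_j$. The interval $Y$ contains $l_{j+1}$, so it lies in the left half of $Z_{j+1}$. Hence $e_{j+1}\ge z+R_{j+1}/2\ge z+R_j^2$. With (3), this gives
$$r_j<z_j<r_{j+2}\qquad(1\le j\le3k-2).$$

Choose the $k$ letters of $K^*(Y')$ with left ends $z_1<z_4<\dots<z_{3k-2}$. The arc $[z_j,z_{j+3}]$ contains $[r_{j+2},r_{j+3}]$, and all earlier arcs lie in $[l_1,r_{j+2}]$. By (4) for $K(Y)$, these arcs increase in rank for every $\pi\in\mathcal U$. Step 4, applied to $Y'$, completes the proof. ∎

## 3. From monotone ranks to rapid growth

A *size function* assigns a number $\varphi[p,q]\ge0$ to each interval of positions, subject to three conditions:

- $\varphi[p,p]=0$.
- $\varphi$ is monotone under inclusion.
- $\sum_i\varphi(J_i)\le2\varphi(J)$ whenever the intervals $J_i\subseteq J$ have disjoint interiors.

Given $q_1<\dots<q_m$, we say that $\varphi$ is

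- *expanding* if $\varphi[q_i,q_{i+1}]\ge64\,\varphi[q_1,q_i]$ for all $1<i<m$;
- *contracting* if $\varphi[q_{i-1},q_i]\ge64\,\varphi[q_i,q_m]$ for all $1<i<m$.

**Lemma 4.** *For every size function $\varphi$, the gaps can be given weights so that the following hold for every interval $J=[p,q]$ with $p<q$.*

*(i) Some gap in $J$ has weight at least $\varphi(J)$.*

*(ii) If $J$ contains four gaps of weight at least $\theta$, then $\varphi(J)\ge\theta$.*

**Proof.** Split $[1,N]$ recursively. Given $[p,q]$ with $p<q$, take the largest $i\in\{p,\dots,q-1\}$ with $\varphi[p,i]\le\varphi[i,q]$. Then
$$\varphi[i,q]\ge\varphi[p,i]\qquad\text{and}\qquad\varphi[p,i+1]\ge\varphi[i+1,q]. \tag{8}$$
Give the gap $i+\frac12$ the weight $\varphi[p,q]$, and recurse on the two children $[p,i]$ and $[i+1,q]$.

The first gap of $J$ to be cut is cut from an interval containing $J$. This proves (i).

For (ii), we may assume $\theta>0$. Stop the recursion at intervals with $\varphi<\theta$, and call these intervals *pieces*. By monotonicity, the gaps that have been cut are exactly those of weight at least $\theta$. Thus $J$ contains three consecutive pieces. Let $Q$ be the middle one.

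If the sibling of $Q$ is a piece, then their parent lies in $J$ and has $\varphi\ge\theta$. Otherwise the sibling has $\varphi\ge\theta$. By (8), so does the interval obtained by extending $Q$ one position toward its sibling, and this interval lies in $J$. ∎

**Proposition 5.** *For all $d\ge1$ and $k\ge2$ there is a constant $C'$ with the following property. Given a block sequence $S$ with $N$ blocks and $|S|>C'N$, and given $d$ size functions, there is a $k$-chain along whose $2k$ ends each size function is expanding or contracting.*

**Proof.** For each size function, rank the gaps by the weights of Lemma 4, breaking ties arbitrarily. Theorem 3 gives a $512k$-chain whose arcs, which we call *fine* arcs, are monotone in every ranking. Keep every $512$th letter. Each arc $[q_i,q_{i+1}]$ of the resulting $k$-chain consists of $512$ fine arcs.

Suppose the ranks for $\varphi$ increase, and let $1<i<2k$. By Lemma 4(i), each fine arc in $[q_i,q_{i+1}]$ contains a gap of weight at least $\theta=\varphi[q_1,q_i]$. Group these fine arcs into $128$ consecutive groups of four. Each group has $\varphi\ge\theta$ by Lemma 4(ii). Hence $128\theta\le2\varphi[q_i,q_{i+1}]$, and $\varphi$ is expanding. Symmetrically, if the ranks decrease then $\varphi$ is contracting. ∎

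## 4. Excluding the binary cases

Let $f:\mathbb R\to\mathbb R$ be strictly convex, and write $P(x)=(x,f(x))$. For each $x$, fix a supporting line of the graph at $P(x)$, and let $\tau(x)$ be its slope. For $p<q$, let $\ell_{p,q}$ be the affine function agreeing with $f$ at $p$ and $q$. Its slope lies between $\tau(p)$ and $\tau(q)$. Define
$$X[p,q]=q-p,\qquad M[p,q]=\tau(q)-\tau(p),\qquad W[p,q]=\max_{[p,q]}\,(\ell_{p,q}-f),$$
and let all three vanish when $p=q$.

These functions satisfy the three conditions for a size function. For $X$ and $M$ this follows from additivity. Convexity shows that $W$ is monotone. For the last condition, the concave function $h=\ell_{p,q}-f$ has total variation $2W[p,q]$ on $[p,q]$. For a subinterval $J$ we have $W(J)\le\max_Jh-\min_Jh$, which is at most the variation of $h$ on $J$.

The next lemma is where straightness is essential.

**Lemma 6.** *Suppose each of $X,M,W$ is expanding or contracting along real numbers $q_1<\dots<q_{22}$. Let $P_1,\dots,P_6$ be the points of the graph over $q_3,q_6,q_9,q_{14},q_{17},q_{20}$. Then no point of the segment $P_2P_5$ lies strictly below both of the lines $P_1P_4$ and $P_3P_6$.*

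**Proof.** The statement is invariant under reflection in a vertical line, so assume that $M$ is expanding. Subtracting an affine function from $f$ changes neither $X,M,W$ nor the conclusion. So assume also that $\tau(q_1)=0$. Then $f$ is increasing on $[q_1,\infty)$, and
$$\tau(q_{i+1})\ge64\,\tau(q_i)\qquad(1\le i<22).$$

For $1\le j\le5$, write $P_{j+1}-P_j=(u_j,v_j)$ and $m_j=v_j/u_j$. All these numbers are positive. Each side $P_jP_{j+1}$ lies over an interval $[q_\beta,q_\gamma]$ with $\beta\ge3$ and $\gamma\ge\beta+3$.

Say that a positive sequence *grows* if each term is at least $16$ times the preceding term, and *shrinks* if its reverse grows. We first show that $(m_j)$ grows and that one of the following holds:

1. $(u_j)$ and $(v_j)$ both grow.
2. $(u_j)$ shrinks and $(v_j)$ grows.
3. $(u_j)$ and $(v_j)$ both shrink.

*Suppose $X$ is expanding.* Then $(u_j)$ grows. If side $j\ge2$ lies over $[q_\beta,q_\gamma]$, then $[q_{\gamma-1},q_\gamma]$ makes up at least half of that interval. Hence
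$$m_j\ge\tfrac12\tau(q_{\gamma-1})\ge32\,\tau(q_\beta)\ge32\,m_{j-1}.$$
So $(m_j)$ grows, and case 1 holds.

*Suppose $X$ is contracting.* Then $(u_j)$ shrinks. Whenever $\gamma\ge\beta+2$, the interval $[q_{\beta+1},q_\gamma]$ makes up at most $1/64$ of $[q_\beta,q_\gamma]$. So the chord over $[q_\beta,q_\gamma]$ has slope at most
$$\tau(q_{\beta+1})+\tau(q_\gamma)/64\le\tau(q_\gamma)/32. \tag{9}$$
In particular, $(m_j)$ grows.

Let side $j$ lie over $[q_\beta,q_\gamma]$. We claim that
$$W[q_\beta,q_\gamma]\le v_j\le4W[q_{\beta-2},q_\gamma]. \tag{10}$$
The first inequality holds because $f$ is increasing. For the second, let $u'=q_\beta-q_{\beta-2}$, and let $m'$ be the slope of the chord over $[q_{\beta-2},q_\beta]$. Then $u'\ge u_j$, and $m'\le m_j/2$ by (9). At $q_\beta$, the chord over $[q_{\beta-2},q_\gamma]$ lies above the graph by
$$\frac{u'u_j}{u'+u_j}\,(m_j-m')\ge\frac{v_j}4.$$
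This proves (10).

If $W$ is expanding, then (10) gives, for $j\le4$,
$$v_{j+1}\ge W[q_\gamma,q_{\gamma+1}]\ge64\,W[q_1,q_\gamma]\ge16v_j,$$
which is case 2. If $W$ is contracting, then (10) gives, for $j\ge2$,
$$v_{j-1}\ge W[q_{\beta-3},q_{\beta-2}]\ge64\,W[q_{\beta-2},q_{22}]\ge16v_j,$$
which is case 3.

Now let $A_{ijk}$ be twice the area of the triangle $P_iP_jP_k$. Suppose that $(1-t)P_2+tP_5$, with $0\le t\le1$, lies strictly below both lines. The point $P_2$ is below the line $P_1P_4$ and above the line $P_3P_6$. The opposite holds for $P_5$. Since signed area is affine in each point,
$$(1-t)A_{124}>tA_{145}\qquad\text{and}\qquad tA_{356}>(1-t)A_{236}.$$
These inequalities force $0<t<1$, and multiplying them gives
$$\kappa:=\frac{A_{145}A_{236}}{A_{124}A_{356}}<1. \tag{11}$$

For $i<j$, put $c_{ij}=u_iv_j-u_jv_i=u_iv_j(1-m_i/m_j)$. Then $u_iv_j/2\le c_{ij}\le u_iv_j$. Expanding the four areas as cross products gives
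$$\kappa=\frac{(c_{14}+c_{24}+c_{34})(c_{23}+c_{24}+c_{25})}{(c_{12}+c_{13})(c_{35}+c_{45})}.$$
The denominator is at most $u_1(v_2+v_3)(u_3+u_4)v_5$. In each case we keep one term of the numerator.

| Case | Term kept | Denominator at most | Lower bound for $16\kappa$ |
|---|---|---|---|
| 1 | $c_{34}c_{25}$ | $4u_1v_3u_4v_5$ | $(u_2/u_1)(m_4/m_3)$ |
| 2 | $c_{14}c_{25}$ | $4u_1v_3u_3v_5$ | $(u_2/u_3)(v_4/v_3)$ |
| 3 | $c_{14}c_{23}$ | $4u_1v_2u_3v_5$ | $(v_4/v_5)(m_3/m_2)$ |

Every ratio in the last column is at least $16$. So $\kappa\ge16$, contradicting (11). ∎

## 5. Proof of Theorem 1

### 5.1. Reduction to the graph of a function

For each zone cell, choose a point of $\Gamma$ in its closure. These finitely many points lie on the boundary of a bounded convex polygon $\Pi$ with nonempty interior. Place the origin inside $\Pi$.

On each zone cell, the gauge function of $\Pi$ takes a nondegenerate interval of values whose closure contains $1$. So for small $\eta>0$, every zone cell meets the boundary of $(1+\eta)\Pi$ or of $(1-\eta)\Pi$. It therefore suffices to bound the complexity of the open cells that meet the boundary of a convex polygon.

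Rotate so that no line of $L$ and no side of the polygon is vertical. By symmetry, it suffices to treat the lower boundary of the polygon. This is part of the graph of a convex function $f_0:\mathbb R\to\mathbb R$. Put
$$f(x)=f_0(x)+\varepsilon x^2+\delta.$$
Cells are open, so for small $\varepsilon,\delta>0$ the graph of $f$ still meets all the cells in question. By avoiding finitely many values of $\delta$, we ensure that the graph contains no vertex of the arrangement and that no line of $L$ is a supporting line.

The function $f$ is strictly convex and grows quadratically. Each line $a\in L$ either lies entirely below the graph, or crosses it at two abscissas $\lambda(a)<\rho(a)$. In the second case, $a$ is above the graph exactly between these abscissas, and we call the segment between the two crossings its *chord*.

The graph meets at most $2n+1$ cells. In each of them choose one point $P(z)$. Call $z$ *marked*, and call the cell $\Delta_z$. An edge of $\Delta_z$ is a *floor edge* or a *ceiling edge* according as its line lies below or above the cell. From left to right, the floor edges have increasing slopes and the ceiling edges have decreasing slopes. A ceiling edge is *inner* if it is contained in the chord of its line.

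### 5.2. Edges other than inner ceiling edges

A linear bound for these edges is known (see [9]). We include a short proof.

Let $e$ be a floor edge of $\Delta_z$ on a line $b$, with left and right neighbouring floor edges on lines $a$ and $c$. Suppose the slope of $c$ is at most $\tau(z)$. Then $a$ and $c$ both pass below $P(z')$ for every $z'\ge z$. The part of $b$ on or above both $a$ and $c$ is exactly $e$, and the only cell immediately above $e$ is $\Delta_z$. So $z$ is the largest marked abscissa whose cell has a floor edge on $b$. Each line therefore carries at most one edge of this kind.

A symmetric argument applies if the slope of $a$ is at least $\tau(z)$. These two cases cover all but at most four floor edges of each cell. Thus there are at most $2n+4(2n+1)$ floor edges.

Next, let $e$ be a ceiling edge on $b$ that extends to the right of $\rho(b)$ and is not the last ceiling edge of its cell. Let the next ceiling edge lie on $c$, and let $v=b\cap c$. The line $c$ is above $b$ to the left of $v$, so every marked point below $b$ is also below $c$. To the right of $v$, the line $b$ is above $c$. Hence $e$ is the rightmost ceiling edge on $b$ among all the cells $\Delta_z$.

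With the mirror-image argument, this shows that at most $2n+2(2n+1)$ ceiling edges are not inner.

### 5.3. Inner ceiling edges

List the marked abscissas and all the numbers $\lambda(a),\rho(a)$ as $x_1<\dots<x_N$. They are distinct, and $N\le4n+1$. Define $S=B_1\cdots B_N$, with lines as letters, as follows.

- If $x_p$ is $\lambda(a)$ or $\rho(a)$, then $B_p$ is the single letter $a$.
- If $x_p=z$ is marked, then $B_p$ lists the lines of the inner ceiling edges of $\Delta_z$ from left to right.

For each occurrence at a marked abscissa $z$, choose a *witness* in the relative interior of the corresponding edge. The witness lies strictly above the graph. It also lies strictly below every other line of $L$ that passes above $P(z)$.

**Lemma 7.** *$S$ is a block sequence.*

**Proof.** Only $ababa$-freeness needs proof. Suppose two letters form an alternation of length five, and name them so that $\lambda(a)<\lambda(b)$. Then $S$ contains a copy of $ababa$ whose first two terms are the first occurrences of $a$ and $b$.

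The third term is at a marked abscissa $z\in(\lambda(b),\rho(b))$. Its witness $w\in a$ is below $b$ and above the graph, so the abscissa of $w$ also lies in $(\lambda(b),\rho(b))$. At $\lambda(b)$, the line $a$ is above $b$. Hence the two lines cross at a point $v$ between $\lambda(b)$ and $w$, and $a$ is below $b$ to the right of $v$. In particular, $\rho(a)<\rho(b)$.

The fourth term is therefore at a marked abscissa $z'$ with $z\le z'<\rho(a)$. Its witness $w'\in b$ is below $a$, so it lies to the left of $v$. If $z=z'$, this contradicts the left-to-right order within the block.

If $z<z'$, consider the convex region above the graph and below both lines. The points $P(z),P(z'),w,w'$ lie on its boundary in this cyclic order. So the segments $P(z)w$ and $P(z')w'$ intersect. Apart from the distinct endpoints $w$ and $w'$, which lie in no cell, these segments are contained in the disjoint cells $\Delta_z$ and $\Delta_{z'}$. This is a contradiction. ∎

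Regard $X,M,W$ as size functions on positions through the map $p\mapsto x_p$. Let $C'$ be the constant of Proposition 5 for $d=3$ and $k=11$.

Suppose $|S|>C'N$. Then there is a chain $a_1,\dots,a_{11}$ such that each of $X,M,W$ is expanding or contracting along the abscissas $q_1<\dots<q_{22}$ of its ends. In the notation of Lemma 6, the chords of $a_3,a_6,a_9$ are $P_1P_4$, $P_2P_5$ and $P_3P_6$.

By the definition of a chain, $a_6$ occurs at a marked abscissa $z$ with $q_{11}<z<q_{12}$. Both $a_3$ and $a_9$ pass above $P(z)$. So the witness of this occurrence is a point of the segment $P_2P_5$ strictly below both of those lines. This contradicts Lemma 6.

The number of inner ceiling edges is therefore at most $|S|\le C'(4n+1)$. Together with Sections 5.1 and 5.2, this proves Theorem 1. ∎

## 6. Proof of Corollary 2

(a) Let $\Pi$ be the convex hull of the endpoints, all of which lie on $\partial\Pi$. Let $L$ be the set of lines spanned by the segments. In the interior of $\Pi$, the union of the lines equals the union of the segments.

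Let $v$ be a vertex of the unbounded face that is not an endpoint. It is a crossing of two segments, so it lies in the interior of $\Pi$. Follow a path in the unbounded face from a point very near $v$ until it first reaches $\partial\Pi$. Before that moment, the path stays in a single cell of $L$. So $v$ is a vertex of a cell in the zone of $\partial\Pi$, and Theorem 1 shows that there are $O(n)$ such vertices. Every breakpoint of the lower envelope is either such a vertex or has the abscissa of an endpoint.

(b) Each line component of the curve is a convex curve. Cut the remaining components at their singular points, inflection points and points with a vertical tangent. By Bézout's theorem, this leaves $O_D(1)$ points and arcs, and each arc is the graph of a convex or concave function. Apply Theorem 1 to each piece. ∎
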